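\documentclass[11pt,centertags]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\numberwithin{equation}{section}

\def\p{\partial}
\def\mb{\mathbb}
\def\mc{\mathcal}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{defn}[thm]{Definition}

\begin{document}

\title[Finsler pseudo-metrics on manifolds of general type]{Manifolds of general type without negatively curved complex Finsler pseudo-metrics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We disprove Yau's conjecture that every algebraic manifold of general type admits a complex Finsler metric of negative holomorphic sectional curvature, possibly degenerate along a subvariety. For large $n$ and $n+3\leq d\leq cn^2/\log n$, most hypersurfaces of degree $d$ in $\mb{P}^{n+1}$ carry no non-zero Finsler pseudo-metric of semi-negative curvature, however singular. As an application, these canonically polarized manifolds carry smooth complex Finsler metrics, not necessarily pseudoconvex, of positive holomorphic sectional curvature.
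\end{abstract}
\maketitle
\tableofcontents

\section*{Introduction}

The subject of this paper is the relation between the holomorphic sectional curvature of complex Finsler metrics and the positivity of the canonical bundle. Wu--Yau \cite{WY} and Tosatti--Yang \cite{TY} showed that a compact K\"ahler manifold of negative holomorphic sectional curvature has ample canonical bundle. A recent preprint of Qin and Tian \cite[Corollary 6.2]{QT} extends this to Finsler metrics on compact complex manifolds. The converse fails, because a canonically polarized manifold may contain rational curves. Yau proposed to repair it by letting the metric degenerate. We take the formulation from the introduction of \cite{Wan}.

\medskip
\noindent{\bf Conjecture} (Yau). {\it General type is equivalent, for algebraic manifolds, to the existence of a complex Finsler metric of strongly negative holomorphic sectional curvature, where degeneration along a subvariety is permitted.}
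\medskip

By the Ahlfors--Schwarz lemma, such a metric confines all entire curves to its degeneracy locus, so this is a metric form of the Green--Griffiths--Lang conjecture.

The closest earlier result is due to Demailly \cite[\S 8]{Dem97}, who constructed hyperbolic surfaces with no \emph{non-degenerate} Finsler metric of negative curvature; see \cite{BG} for further examples in the Hermitian case. His obstruction is a single curve with a very bad singularity, and it does not apply to metrics which vanish along that curve. Sakai \cite{Sakai} showed that smooth hypersurfaces of dimension at least two have no symmetric differentials. This excludes the pseudo-metrics built from such differentials, but a general pseudo-metric only has to be curved in the tautological directions. In favour of the conjecture, every projective manifold of general type has negatively twisted jet differentials of high order \cite{Dem11}.

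We show that the conjecture is false, and that it fails for typical hypersurfaces. A \emph{Kostlan hypersurface} of degree $d$ in $\mb{P}^{n+1}$ is the zero set of
\begin{align}\label{kostlan}
F_0(z)=\sum_{|\alpha|=d}g_\alpha\sqrt{d!/\alpha!}\;z^\alpha,
\end{align}
where the $g_\alpha$ are independent standard complex Gaussian variables. Put $\omega_{FS}=\sqrt{-1}\p\bar\p\log|z|^2$. The pseudo-metrics below are only assumed to be upper semicontinuous, and they may vanish on any set (see Definition \ref{def:pseudo}).

\begin{thm}\label{main}
There are absolute constants $c>0$ and $n_0$ with the following property. Let
$$n\geq n_0,\qquad n+3\leq d\leq \frac{c\,n^2}{\log n}.$$
With probability at least $1-e^{-n}$, a Kostlan hypersurface $M\subset\mb{P}^{n+1}$ of degree $d$ is smooth, $K_M$ is ample, and every $\omega_{FS}$-semi-negative Finsler pseudo-metric on $M$ vanishes identically. In particular, every Finsler pseudo-metric of semi-negative holomorphic sectional curvature on $M$ vanishes identically.
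\end{thm}

\begin{cor}\label{yau}
Let $M$ satisfy the conclusion of Theorem \ref{main}, and let $Z\subsetneq P(TM)$ be a closed analytic subset. Then there is no complex Finsler metric over $P(TM)\setminus Z$ which has $K_G\leq 0$ and is bounded above by a Hermitian metric on $M$. Hence Yau's conjecture fails in every sufficiently large dimension.
\end{cor}

The upper bound says that the metric may degenerate along $Z$ but has no poles there. Some such condition is implicit in the conjecture, since every projective manifold has a Zariski open subset with a negatively curved metric.

We next consider positive curvature. X. Yang \cite{Yang16} proved that a compact Hermitian manifold with semi-positive, not identically zero, holomorphic sectional curvature has Kodaira dimension $-\infty$. Wan \cite{Wan} extended this to strongly pseudoconvex Finsler metrics satisfying an additional equation. For general Finsler metrics we prove the following alternative.

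\begin{thm}\label{dual}
On a compact connected complex manifold $M$ of dimension at least two, exactly one of the following exists:
\begin{enumerate}
\item a non-zero Finsler pseudo-metric of semi-negative holomorphic sectional curvature;
\item a smooth complex Finsler metric $G$ with $\inf K_G>0$.
\end{enumerate}
\end{thm}

\begin{cor}\label{pos}
In every sufficiently large dimension there is a projective manifold $M$ with ample canonical bundle, all of whose subvarieties are of general type, which carries a smooth complex Finsler metric of positive holomorphic sectional curvature.
\end{cor}

\begin{rem}
(1) Guo, Hou and Xie \cite[Theorem 1.1]{GHX} state that, for large $n$, almost every hypersurface of degree $d\geq 2n$ in $\mb{P}^{n+1}$ is Kobayashi hyperbolic. Granting this, the manifolds in Theorem \ref{main} and Corollaries \ref{yau} and \ref{pos} can be taken Kobayashi hyperbolic. We do not use \cite{GHX} elsewhere.

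(2) We do not claim that the metric in Corollary \ref{pos} is pseudoconvex, so the strongly pseudoconvex case of the question in \cite{Wan} is not settled here. Our method also gives no counterexample to Yau's conjecture in small dimension.
\end{rem}

Theorem \ref{main} is proved by a maximum principle on the set of unit tangent vectors whose tangent line stays very close to $M$ over a disc of radius $\rho\approx\sqrt{n/d}$. Moving inside a tangent space improves this closeness by a factor of about $e^{-d\rho^4}$, at a small cost in the size of the pseudo-metric. When $d\rho^4$ is a large multiple of $\log n$, the improved line can be bent into a holomorphic disc in $M$ whose boundary tangents belong to the original set. The positive curvature of the line then produces a gain which exceeds the cost.

Estimating subharmonic functions by successive analytic discs is the idea of Poletsky's theory \cite{Pol}, and lines with high order of contact are a familiar tool for hypersurfaces \cite{CR}. The proof of Theorem \ref{dual} follows the Hahn--Banach method of Sullivan \cite{Sul} and Harvey--Lawson \cite{HL}. The theorem is a directed analogue of Yang's characterization of line bundles that are not pseudo-effective \cite{Yang19}.

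\section{Holomorphic sectional curvature of Finsler pseudo-metrics}

This section contains the definitions, with the conventions of \cite{Wan}, and two elementary lemmas.

Let $M$ be a connected complex manifold of dimension $n$. Write $(TM)^o$ for the complement of the zero section in $TM$, put $P(TM)=(TM)^o/\mb{C}^*$, and let $\Delta$ be the unit disc. A \emph{complex Finsler metric} is a smooth function $G:(TM)^o\to(0,\infty)$ with $G(\lambda v)=|\lambda|^2G(v)$ for $\lambda\in\mb{C}^*$. Its \emph{holomorphic sectional curvature} at $[v]\in P(TM)$ is
\begin{align}\label{hsc}
K_G([v])=\sup_\varphi\left\{-\frac{2}{G(\varphi'(0))}\,\frac{\p^2\log G(\varphi')}{\p t\,\p\bar t}(0)\right\}\in(-\infty,+\infty],
\end{align}
where $\varphi:\Delta\to M$ runs over the holomorphic maps with $\varphi'(0)\in\mb{C}^*v$. Thus $K_G\leq 0$ means that $\log G(\varphi')$ is always subharmonic. This condition makes sense without smoothness. We count the constant $-\infty$ as (pluri)subharmonic.

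\begin{defn}\label{def:pseudo}
A \emph{Finsler pseudo-metric} is an upper semicontinuous function $G:TM\to[0,\infty)$ with $G(\lambda v)=|\lambda|^2G(v)$ for $\lambda\in\mb{C}$. Let $\omega$ be a smooth closed real $(1,1)$-form, locally equal to $\sqrt{-1}\p\bar\p\psi$. We call $G$ \emph{$\omega$-semi-negative} if $\log G(\varphi')+\psi\circ\varphi$ is subharmonic for every holomorphic disc $\varphi$ and every local potential $\psi$. For $\omega=0$ we say that $G$ has \emph{semi-negative holomorphic sectional curvature}.
\end{defn}

A pseudo-metric of semi-negative curvature is $\omega$-semi-negative for every $\omega\geq0$.

\begin{lemma}\label{basic}
Let $G$ be $\omega$-semi-negative.
\begin{enumerate}
\item The function $\log G$ is plurisubharmonic on each tangent space.
\item If $G$ vanishes on a non-empty open subset of $TM$, then $G\equiv0$.
\end{enumerate}
\end{lemma}

\begin{proof}
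(1) In local coordinates, apply the sub-mean value inequality to the disc $\varphi(t)=z+\epsilon(tv+t^2b/2)$ and cancel $\log\epsilon^2$. Letting $\epsilon\to0$, upper semicontinuity and Fatou's lemma give
$$\log G(z,v)\leq\frac1{2\pi}\int_0^{2\pi}\log G(z,v+e^{i\theta}b)\,d\theta.$$

(2) Let $\Omega$ be the interior of the set of points $z$ with $G|_{T_zM}\equiv0$. It is non-empty by (1). Let $B$ be a coordinate ball meeting $\Omega$, and let $y\in B$ and $z\in\Omega\cap B$ with $z\neq y$. Along the disc $\varphi(t)=y+t(z-y)$ in $B$, the subharmonic function of Definition \ref{def:pseudo} equals $-\infty$ on an open set, hence everywhere. So $G(y,z-y)=0$ for an open set of $z$, and $G|_{T_yM}\equiv0$ by (1). Thus $B\subset\Omega$, and $\Omega=M$ by connectedness.
\end{proof}

\begin{lemma}\label{degenerate}
Let $M$ be a projective submanifold of a projective space, and let $Z\subsetneq P(TM)$ be a closed analytic subset. Suppose that $G$ is a complex Finsler metric over $P(TM)\setminus Z$, bounded above by a Hermitian metric on $M$, with $K_G\leq0$. Then $M$ carries a non-zero $\omega_{FS}$-semi-negative pseudo-metric.
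\end{lemma}

\begin{proof}
For suitable $k,l\geq1$ there is a non-zero section $s$ of $\mc{O}_{P(TM)}(k)\otimes\mc{O}_M(l)$ vanishing on $Z$. Regard $s$ as an $\mc{O}_M(l)$-valued function on $TM$ which is homogeneous of degree $k$, and measure it with the Fubini--Study metric. For $0<\epsilon<1/(k+l)$ put
$$G_\epsilon=G^{1-k\epsilon}|s|^{2\epsilon},$$
extended by zero over $Z$ and the zero section. This is a non-zero continuous pseudo-metric. Along a disc $\varphi$, the function $\log G_\epsilon(\varphi')+\psi\circ\varphi$ is either identically $-\infty$, or subharmonic outside a discrete set at which it tends to $-\infty$. In both cases it is subharmonic.
\end{proof}

\section{Random hypersurfaces and their tangent lines}

The aim of this section is a quantitative transversality property of Kostlan hypersurfaces. From now until the end of Section \ref{sec:vanish}, $n$ is large and $n+3\leq d\leq n^2$. We put $W=\mb{C}^{n+2}$ and
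\begin{align}\label{param}
m=\Big\lfloor\frac n{32}\Big\rfloor,\qquad \rho=\frac1{100}\sqrt{\frac md},\qquad r=\sqrt{1-\rho^2},
\end{align}
$$\beta_k=\binom dk^{1/2},\qquad w(t)=(1+|t|^2)^{1/2}.$$
Note that $n^{-2}\leq\rho^2\leq10^{-5}$. The letter $C$ denotes absolute constants which may change from line to line.

\subsection{Polynomials along a line}

\begin{lemma}\label{one}
Let $h(t)=\sum h_kt^k$ be holomorphic near $\overline\Delta$, with $|h|\leq w^d$ on $\overline\Delta$.
\begin{enumerate}
\item For $k\leq d/2$ one has $|h_k|\leq\sqrt{d+1}\,\beta_k$.
\item If $h=O(t^m)$ at $0$, then $|h(t)|\leq e^{-2m}$ for $|t|\leq8\rho$.
\end{enumerate}
\end{lemma}

\begin{proof}
Cauchy's inequality on the circle $|t|^2=k/(d-k)$ gives
$$|h_k|^2\leq \frac{d^d}{k^k(d-k)^{d-k}}\leq(d+1)\binom dk.$$
For (2), use the Schwarz lemma on the disc $|t|\leq100\rho$, where $w^d\leq e^{m/2}$. It gives $|h(t)|\leq(0.08)^me^{m/2}\leq e^{-2m}$.
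\end{proof}

Let $F$ be a homogeneous polynomial of degree $d$ on $W$, and write $\|F\|=\max_{|y|=1}|F(y)|$. Suppose that $\|F\|\leq1$. Cauchy's inequalities give
$$|dF_y|\leq ed\,|y|^{d-1},\qquad |d^2F_y|\leq Cd^2|y|^{d-2}.$$
Hence, for $|y|\geq1$ and $|h|\leq1/d$,
\begin{align}\label{taylor}
\begin{split}
|dF_{y+h}-dF_y|&\leq n^C|h|\,|y|^d,\\
|F(y+h)-F(y)-dF_y(h)|&\leq n^C|h|^2|y|^d.
\end{split}
\end{align}
For an orthonormal pair $(x,v)$ in $W$ we have $|x+tv|=w(t)$. Define $q_k(x,v)\in W^*$ by
\begin{align}\label{qk}
dF_{x+tv}=\sum_{k}\beta_k\,q_k(x,v)\,t^k.
\end{align}
Apply Lemma \ref{one}(1) to $dF_{x+tv}$ and to $dF_{x+tv}-dF_{x'+tv'}$, where $(x',v')$ is a second orthonormal pair. For $k\leq m$ we obtain
\begin{align}\label{lip}
|q_k(x,v)|\leq n^C,\qquad |q_k(x,v)-q_k(x',v')|\leq n^C(|x-x'|+|v-v'|).
\end{align}

Assume that $M=\{F=0\}\subset\mb{P}^{n+1}$ is smooth, and let $\hat M=\{x\in W:|x|=1,\ F(x)=0\}$. For $x\in\hat M$ put
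$$T_x=\{v\in W: v\perp x,\ dF_x(v)=0\}.$$
We identify $v\in T_x$ with the velocity at $t=0$ of the curve $[x+tv]$, so that $T_x=T_{[x]}M$.

\begin{defn}
Let $x\in\hat M$ and let $v\in T_x$ be a unit vector. The pair $(x,v)$ is \emph{$\sigma$-regular} if
\begin{align}\label{regular}
\Big|\sum_{k=1}^m\lambda_k\,q_k(x,v)|_{T_x}\Big|\geq\sigma|\lambda|\qquad\text{for all }\lambda\in\mb{C}^m.
\end{align}
Equivalently, the map $(q_1,\dots,q_m):T_x\to\mb{C}^m$ has a right inverse of norm at most $1/\sigma$.
\end{defn}

\subsection{Transversality}

We cannot expect every pair to be regular. What we need is a large sphere of regular pairs near each pair.

\begin{prop}\label{generic}
There is an absolute constant $A_0$ such that, with $\sigma=n^{-A_0}$ and $F=F_0/n$, the following hold with probability at least $1-e^{-n}$.
\begin{enumerate}
\item[\bf R1)] $\|F\|\leq1$ and $M$ is smooth.
\item[\bf R2)] $|dF_x|\geq\sigma$ for some $x\in\hat M$.
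\item[\bf R3)] For every $x\in\hat M$ and every unit vector $v_0\in T_x$, there is a linear subspace $\Lambda\subset T_x\cap v_0^\perp$ of dimension at least $m+1$ such that $(x,rv_0+\rho b)$ is $\sigma$-regular for all unit vectors $b\in\Lambda$.
\end{enumerate}
\end{prop}

\begin{proof}
We use the covariance formula
\begin{align}\label{cov}
\mb{E}\big[F_0(y)\overline{F_0(z)}\big]=\langle y,z\rangle^d.
\end{align}

{\bf R1)} Smoothness holds almost surely. Take a $1/(6d)$-net of the unit sphere of $W$ with at most $(Cd)^{2n+4}$ points. Since $F_0$ is $ed\|F_0\|$-Lipschitz on the unit ball, $\|F_0\|$ is at most twice the maximum of $|F_0|$ on the net. Hence $\|F_0\|>n$ has probability at most $(Cd)^{2n+4}e^{-n^2/4}\leq e^{-2n}$.

{\bf R2)} Condition on the restriction of $F$ to the plane of the first two coordinates, and choose a unit zero $x$ in this plane. The $n$ partial derivatives of $F$ at $x$ in the other coordinates involve only the remaining coefficients. They are independent Gaussians of variance $d/n^2$. So $|dF_x|<\sigma$ has probability at most $(\sigma^2n^2/d)^n\leq e^{-2n}$, provided $A_0\geq1$.

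{\bf R3)} Fix mutually orthogonal subspaces $E_1,\dots,E_4\subset W$ of dimension $m+4$. Let $\mc{P}$ be the set of tuples of unit vectors
$$\mathbf{p}=(x,v_0,\xi;\ b_1,\dots,b_4;\ \lambda^1,\dots,\lambda^4)\in W^3\times\prod_{j=1}^4E_j\times(\mb{C}^m)^4$$
such that $v_0\perp x$, $\xi\perp x$ and $b_j\perp x,v_0$. This set does not depend on $F$. It lies in a real vector space of dimension $6n+16m+44\leq7n$. Put $v_j=rv_0+\rho b_j$ and
$$N(\mathbf{p})=\max_{1\leq j\leq4}\Big|\sum_{k=1}^m\lambda^j_k\,q_k(x,v_j)|_{\{x,\xi\}^\perp}\Big|.$$

Suppose that R1) holds and R3) fails at $(x,v_0)$. Each of the spaces $E_j\cap T_x\cap v_0^\perp$ has dimension at least $m+1$, so each contains a unit vector $b_j$ for which $(x,v_j)$ is not $\sigma$-regular. Choosing $\xi$ with $T_x=\{x,\xi\}^\perp$, we obtain $\mathbf{p}\in\mc{P}$ with $N(\mathbf{p})<\sigma$. By (\ref{lip}), $N$ is $n^C$-Lipschitz on $\mc{P}$. Therefore $N<2\sigma$ at some point of a fixed $\sigma n^{-C}$-net of $\mc{P}$, which we can choose with at most $(n^C/\sigma)^{7n}$ points.

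Now fix $\mathbf{p}$. Choose orthonormal vectors $e_1,\dots,e_{n-5}$ orthogonal to $x,v_0,\xi,b_1,\dots,b_4$, and put
$$Z_{ji}=\sum_{k=1}^m\lambda^j_k\,q_k(x,v_j)(e_i).$$
Then $|Z_{ji}|\leq N(\mathbf{p})$. Differentiating (\ref{cov}) gives
$$\mb{E}\big[dF_{x+tv_j}(e_i)\,\overline{dF_{x+sv_l}(e_{i'})}\big]=\delta_{ii'}\frac d{n^2}\big(1+t\bar s\langle v_j,v_l\rangle\big)^{d-1}.$$
Comparing coefficients, we find
$$\mb{E}\big[Z_{ji}\overline{Z_{li'}}\big]=\delta_{ii'}\sum_{k=1}^m\frac{d-k}{n^2}\,\lambda^j_k\,\overline{\lambda^l_k}\,\langle v_j,v_l\rangle^k.$$
Since $\langle v_j,v_l\rangle=r^2$ for $j\neq l$, the matrix $(\langle v_j,v_l\rangle^k)_{j,l}$ is at least $(1-r^{2k})I\geq\rho^2I$. As the $\lambda^j$ are unit vectors, the complex Gaussian vector $(Z_{ji})\in\mb{C}^{4(n-5)}$ has covariance at least $\rho^2n^{-2}I\geq n^{-4}I$. Hence $N(\mathbf{p})<2\sigma$ has probability at most $(2\sigma n^2)^{8(n-5)}$.

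Summing over the net, the probability that R1) holds and R3) fails is at most
$$(n^C/\sigma)^{7n}(2\sigma n^2)^{8(n-5)}\leq(n^{C}\sigma^{1/2})^n.$$
The constants $C$ here do not depend on $A_0$, so this is at most $e^{-2n}$ when $A_0$ is large.
\end{proof}

\section{A vanishing theorem for Finsler pseudo-metrics}\label{sec:vanish}

Here we prove Theorem \ref{main}. The argument is deterministic: we fix any $F$ satisfying R1)--R3), and constants $C$ may now depend on $A_0$. Let
$$\eta=n^{-A},$$
where $A$ is a large absolute constant. \emph{No constant $C$ below depends on $A$}, and $A$ is chosen large compared with all of them. Since $d\rho^4=10^{-8}m^2/d$, we can then choose $c>0$ such that $d\leq cn^2/\log n$ implies
\begin{align}\label{key}
\exp(-d\rho^4/4)\leq\eta^2.
\end{align}
Finally $n$ is taken large. In particular, terms of size $n^Ce^{-m}$ are smaller than $\eta^2$.

Let $\mc{S}$ be the set of pairs $(x,v)$, with $x\in\hat M$ and $v\in T_x$ a unit vector, such that
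\begin{align}\label{S}
|dF_x|\geq\sigma/4,\qquad |F(x+tv)|\leq\eta\,w(t)^d\quad\text{for }|t|\leq\rho.
\end{align}

\begin{lemma}\label{interior}
The set $\mc{S}$ has non-empty interior in the space of all such pairs.
\end{lemma}

\begin{proof}
Take $x$ as in R2). For $v\in T_x$, the condition $F(x+tv)=O(t^{m+2})$ consists of $m<n$ homogeneous equations, so it has a unit solution. By Lemma \ref{one}(2), both inequalities in (\ref{S}) are strict at this pair.
\end{proof}

\subsection{Moving in a tangent space}

\begin{lemma}\label{vertical}
Let $(x,v_0)\in\mc{S}$, and let $U$ be plurisubharmonic on $T_x$. There is a unit vector $v\in T_x$ such that $(x,v)$ is $\sigma$-regular, $U(v)\geq U(rv_0)$, and the polynomial $P(t)=F(x+tv)=\sum_{k\geq2}P_kt^k$ satisfies
\begin{align}
|P_k|&\leq n^C\eta\,\beta_k&&\text{for }k\leq m+1,\label{Pk}\\
|P(t)|&\leq2\eta^2w(t)^d&&\text{for }\rho\leq|t|\leq8\rho.\label{Pt}
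\end{align}
\end{lemma}

\begin{proof}
Put $p(t)=F(x+trv_0)$, take $\Lambda$ from R3), and let
$$Y=\{v\in rv_0+\Lambda:\ F(x+tv)-p(t)=O(t^{m+2})\}.$$
This set is cut out by $m$ equations in an affine space of dimension at least $m+1$, so it has no isolated points. It contains the point $rv_0$ of the open unit ball. By the maximum principle on $Y$, there is a unit vector $v\in Y$ with $U(v)\geq U(rv_0)$. Since $\Lambda\perp v_0$, we have $v=rv_0+\rho b$ for a unit vector $b\in\Lambda$. Hence $(x,v)$ is $\sigma$-regular.

For $|t|\leq\rho$, (\ref{S}) gives $|p(t)|\leq\eta\,w(t)^d$. For $|t|\geq\rho$, the bound $\|F\|\leq1$ and (\ref{key}) give
$$\frac{|p(t)|}{w(t)^d}\leq\left(\frac{1+r^2|t|^2}{1+|t|^2}\right)^{d/2}=\left(1-\frac{\rho^2|t|^2}{1+|t|^2}\right)^{d/2}\leq e^{-d\rho^4/4}\leq\eta^2.$$
Thus $|p|\leq\eta w^d$ everywhere. The polynomials $P$ and $p$ have the same coefficients up to order $m+1$, so Lemma \ref{one}(1) yields (\ref{Pk}). Lemma \ref{one}(2) gives $|P-p|\leq2e^{-2m}\leq\eta^2$ for $|t|\leq8\rho$, and (\ref{Pt}) follows.
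\end{proof}

\subsection{Almost linear discs}

\begin{prop}\label{disc}
Let $(x,v)$ be a $\sigma$-regular pair with $|dF_x|\geq\sigma/4$ which satisfies (\ref{Pk}) and (\ref{Pt}). There is a holomorphic map $f:\{|t|<8\rho\}\to W\setminus\{0\}$ with
$$F\circ f=0,\qquad f(0)=x,\qquad f'(0)=v,$$
such that for every $t$ with $|t|=4\rho$:
\begin{enumerate}
\item $|f(t)-x-tv|+|f'(t)-v|\leq n^C\eta$;
\item $(x',v')\in\mc{S}$, where $(x',v')$ is obtained from $(f(t),f'(t))$ by Gram--Schmidt orthonormalization.
\end{enumerate}
\end{prop}

\begin{proof}
Write $q_k=q_k(x,v)$. The map
$$L=(q_0,\dots,q_m):W\to\mb{C}^{m+1}$$
has a linear right inverse $S$ of norm at most $n^C$. Indeed, we first prescribe $q_0=dF_x$, using $|dF_x|\geq\sigma/4$. We then correct $q_1,\dots,q_m$ by a vector of $T_x\subset\ker q_0$, using (\ref{regular}) and (\ref{lip}).

\smallskip
\emph{Step 1: a conic with high order of contact.} For $|a|\leq1/d$ write
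\begin{align}\label{expand}
F(x+tv+t^2a)=P(t)+t^2dF_{x+tv}(a)+E(t,a).
\end{align}
Here $E=\sum_{k\geq4}E_k(a)t^k$, and $|E(t,a)|\leq n^C|a|^2w(t)^d$ on $\overline\Delta$ by (\ref{taylor}). So $|E_k(a)|\leq n^C|a|^2\beta_k$ for $k\leq m+1$. The expression (\ref{expand}) is $O(t^{m+2})$ exactly when
$$q_k(a)=y_k(a):=-\frac{P_{k+2}+E_{k+2}(a)}{\beta_k},\qquad0\leq k\leq m-1.$$
Put $y_m=0$. By (\ref{Pk}) and $\beta_{k+2}\leq d\beta_k$, there is an absolute constant $C_1$ with
$$|S(y(a))|\leq n^{C_1}(\eta+|a|^2).$$
For large $A$, the continuous map $a\mapsto S(y(a))$ preserves the ball $|a|\leq2n^{C_1}\eta$. By Brouwer's theorem it has a fixed point $a$. Put $\gamma(t)=x+tv+t^2a$. Then $F(\gamma(t))=O(t^{m+2})$, and $|F\circ\gamma|\leq ew^d$ on $\overline\Delta$. Lemma \ref{one}(2) gives
\begin{align}\label{residual}
|a|\leq n^C\eta,\qquad|F(\gamma(t))|\leq n^Ce^{-2m}\quad\text{for }|t|\leq8\rho.
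\end{align}

\smallskip
\emph{Step 2: an exact disc.} Consider the linear map which sends $\nu\in W$ to the Taylor coefficients of $dF_{\gamma(t)}(\nu)$ of orders $k=0,\dots,m$, divided by $\beta_k$. By (\ref{taylor}) and Lemma \ref{one}(1), it differs from $L$ by at most $n^C\eta$. So it too has a right inverse of norm at most $n^C$. Choose $\nu$ with
$$|\nu|\leq n^C,\qquad dF_{\gamma(t)}(\nu)=1+O(t^{m+1}).$$
By Lemma \ref{one}(2), $|dF_{\gamma(t)}(\nu)-1|\leq n^Ce^{-2m}$ for $|t|\leq8\rho$. On this disc we also have $w^d\leq e^{m/100}$. Hence, for $g\in\mb{C}$ with $|g|=e^{-m}$, Taylor's formula and (\ref{residual}) give
$$|F(\gamma(t)+g\nu)-g|\leq n^Ce^{-2m}+n^Ce^{m/100}|g|^2<|g|.$$
By Rouch\'e's theorem, the equation $F(\gamma(t)+g\nu)=0$ has exactly one solution $g(t)$ with $|g(t)|<e^{-m}$. It is simple, so it is holomorphic in $t$. Since $F(\gamma(t))=O(t^2)$ and $dF_x(\nu)=1$, we have $g(0)=g'(0)=0$.

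Put $f=\gamma+g\nu$. By Cauchy's inequality and $\rho\geq1/n$,
\begin{align}\label{close}
|f-\gamma|+|f'-\gamma'|\leq n^Ce^{-m}\leq\eta^2\qquad\text{for }|t|\leq4\rho.
\end{align}
Together with (\ref{residual}), this proves (1). For the rest of the proof, fix $t$ with $|t|=4\rho$. Note that $x'\in\hat M$ and $v'\in T_{x'}$.

\smallskip
\emph{Step 3: the gradient at $x'$.} By (\ref{lip}) and Lemma \ref{one}(2), the terms with $k>m$ in (\ref{qk}) have a sum of norm at most $n^Ce^{-2m}$. Moreover,
$$\sum_{k>m}\beta_k^2|t|^{2k}\leq25^{-2m}\,w(100\rho)^{2d}\leq e^{-4m},\qquad w(t)^{2d}\geq1+16d\rho^2\geq4.$$
It follows that $\sum_{k=1}^m\beta_k^2|t|^{2k}\geq w(t)^{2d}/2$. Restrict (\ref{qk}) to $T_x$, where $q_0$ vanishes, and apply (\ref{regular}) with $\lambda_k=\beta_kt^k$. We obtain
$$|dF_{x+tv}|\geq\frac\sigma{\sqrt2}\,w(t)^d-n^Ce^{-2m}\geq\frac\sigma2\,w(t)^d.$$
By (1) and (\ref{taylor}), $|dF_{f(t)}|\geq(\sigma/3)w(t)^d$ and $|f(t)|^{d-1}\leq(4/3)w(t)^d$. Hence $|dF_{x'}|\geq\sigma/4$.

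\smallskip
\emph{Step 4: the tangent line at $x'$.} Write $f'(t)=\alpha f(t)+\ell\,|f(t)|\,v'$. By (1),
\begin{align}\label{ell}
\ell=\frac{|f(t)\wedge f'(t)|}{|f(t)|^2}=\frac{1+O(n^C\eta)}{1+16\rho^2},\qquad|\alpha|\leq2.
\end{align}
Let $|\tau|\leq\rho$. The vector $x'+\tau v'$ is proportional to
$$y=f(t)+\zeta f'(t),\qquad\text{where}\quad\zeta=\frac\tau{\ell-\tau\alpha},\quad|\zeta|\leq2\rho.$$
By homogeneity, it remains to prove that $|F(y)|\leq\eta|y|^d$.

Put $s=t+\zeta$, so that $2\rho\leq|s|\leq6\rho$. By (\ref{close}),
$$y=x+sv+(s^2-\zeta^2)a+O(\eta^2).$$
Therefore (\ref{taylor}) gives
\begin{align}\label{Fy}
F(y)=P(s)+(s^2-\zeta^2)\,dF_{x+sv}(a)+O\big(n^C\eta^2w(s)^d\big).
\end{align}
We have $|P(s)|\leq2\eta^2w(s)^d$ by (\ref{Pt}). Evaluating (\ref{expand}) at $s$ and using (\ref{residual}), we deduce that
$$|s^2dF_{x+sv}(a)|\leq n^C\eta^2w(s)^d.$$
Since $|s^2-\zeta^2|\leq2|s|^2$, equation (\ref{Fy}) yields $|F(y)|\leq n^C\eta^2w(s)^d$. Finally, $|y|^d\geq(1-n^C\eta)^dw(s)^d\geq w(s)^d/2$. So $|F(y)|\leq\eta|y|^d$ for large $A$, and (2) is proved.
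\end{proof}

\subsection{The maximum principle}

\begin{proof}[Proof of Theorem \ref{main}]
By Proposition \ref{generic}, we may assume R1)--R3). The bundle $K_M=\mc{O}_M(d-n-2)$ is ample. Let $G$ be an $\omega_{FS}$-semi-negative pseudo-metric, and put
$$U=\log G,\qquad\mu=\sup_{\mc{S}}U.$$
Since $G$ is upper semicontinuous and $M$ is compact, $\mu<+\infty$.

Take $(x,v_0)\in\mc{S}$. By Lemmas \ref{basic}(1) and \ref{vertical}, there is a pair $(x,v)$ to which Proposition \ref{disc} applies and for which
\begin{align}\label{cost}
U(x,v)\geq U(x,v_0)+\log(1-\rho^2).
\end{align}
Let $f$ be the resulting map, and let $\varphi=[f]$ be the corresponding disc in $M$. The function $U(\varphi')+\log|f|^2$ is subharmonic, and its value at $0$ is $U(x,v)$. For $|t|=4\rho$ we have $\varphi'(t)=\ell v'\in T_{x'}$ with $(x',v')\in\mc{S}$. By (\ref{ell}) and Proposition \ref{disc}(1),
$$U(\varphi'(t))+\log|f(t)|^2\leq\mu+\log\big(\ell^2|f(t)|^2\big)\leq\mu-\log(1+16\rho^2)+n^C\eta.$$
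The same bound therefore holds for $U(x,v)$. Combining it with (\ref{cost}) and $n^C\eta\leq n^{-2}\leq\rho^2$, we get
$$U(x,v_0)\leq\mu-\log\big((1+16\rho^2)(1-\rho^2)\big)+\rho^2\leq\mu-10\rho^2.$$
Taking the supremum over $\mc{S}$ gives $\mu\leq\mu-10\rho^2$, so $\mu=-\infty$. By Lemma \ref{interior} and homogeneity, $G$ vanishes on a non-empty open subset of $TM$. Lemma \ref{basic}(2) gives $G\equiv0$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{yau}]
The first assertion follows from Lemma \ref{degenerate}. For the second, take $d=n+3$ and $n$ large.
\end{proof}

\section{Positive holomorphic sectional curvature}

We now prove Theorem \ref{dual}. Throughout this section, $M$ is a compact connected complex manifold of dimension $n\geq2$.

\subsection{Operators on the projectivized tangent bundle}

Let $Y=P(TM)$, with projection $\pi:Y\to M$. Let $V\subset TY$ be the subbundle
$$V_{[v]}=\{\xi:\pi_*\xi\in\mb{C}v\}.$$
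In local coordinates $(z^1,\dots,z^n;p^2,\dots,p^n)$ with $p^j=v^j/v^1$, it is spanned by the fields $\p/\p p^j$ and $\p/\p z^1+\sum_jp^j\p/\p z^j$. These fields and their brackets span $TY$.

Fix a Hermitian metric $h$ on $M$. The form $\sqrt{-1}\p\bar\p\log h$ on $(TM)^o$ descends to $Y$, and we denote its restriction to $V$ by $\theta$. For a function or distribution $u$ on $Y$, put
$$Du=\sqrt{-1}\p\bar\p u|_V.$$
We regard $\theta$ and $Du$ as Hermitian forms on $V$. The lift $[\varphi']$ of an immersed disc is tangent to $V$, and every non-vertical vector of $V$ is tangent to such a lift. A Hermitian form which takes a negative value does so on a non-vertical vector. Hence, for $G=he^u$ with $u$ smooth, (\ref{hsc}) gives
\begin{align}\label{criterion}
K_G(y)>0\quad\Longleftrightarrow\quad\theta+Du\text{ is not semi-positive at }y.
\end{align}
Since $K_G$ is lower semicontinuous, $K_G>0$ on $Y$ implies $\inf K_G>0$.

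Fix a smooth probability volume form on $Y$. Let $\mc{E}$ be the real Fr\'echet space of smooth Hermitian sections of $V\otimes\overline V$. For $T\in\mc{E}$ and a Hermitian form $\alpha$ on $V$, put $\langle T,\alpha\rangle=\int_Y\mathrm{tr}(T\alpha)$. Let $D^*:\mc{E}\to C^\infty(Y)$ be the adjoint of $D$. For positive definite $T$, define $L_Tu=\mathrm{tr}(T\,Du)$. Its adjoint is $L_T^*g=D^*(gT)$.

\begin{lemma}\label{hormander}
Let $T\in\mc{E}$ be positive definite. The kernel of $L_T^*$ is spanned by a smooth positive function $g_T$. On $C^\infty(Y)$, the range of $L_T$ is $\{g:\int gg_T=0\}$, and the range of $L_T^*$ is $\{g:\int g=0\}$.
\end{lemma}

\begin{proof}
Locally $L_T=\sum X_j^2+X_0$, where the real vector fields $X_j$, $j\geq1$, span $V$ and so generate $TY$ under brackets. By H\"ormander's theorem \cite{Hor}, $L_T$ and $L_T^*$ are hypoelliptic and satisfy subelliptic estimates. Thus they have compact resolvents, and the Fredholm alternative holds in $C^\infty(Y)$.

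By Bony's strong maximum principle for such operators \cite{Bony}, $\ker L_T$ consists of the constants. So $\ker L_T^*$ is spanned by one function $g_T$, and the ranges are as stated. The range of $L_T$ contains no positive function, because $L_Tu\leq0$ at a maximum point of $u$. Hence $g_T$ does not change sign, and we take $g_T\geq0$. Bony's principle applied to $L_T^*$ gives $g_T>0$.
\end{proof}

\begin{lemma}\label{distribution}
If $\theta+Du\geq0$ for some distribution $u$ on $Y$, then $M$ carries a non-zero pseudo-metric of semi-negative holomorphic sectional curvature.
\end{lemma}

\begin{proof}
Consider the distribution $U=u+\log h$ on $(TM)^o$. In a coordinate chart, the complex affine group acts transitively on the pairs $(z,v)$ with $v\neq0$, and it preserves $V$. Averaging $U$ against a smooth approximate identity on this group gives smooth functions $U_\epsilon\to U$. Each $U_\epsilon(\varphi')$ is subharmonic along immersed discs. In particular, for $|a|,|b|\leq1$ and small $\delta>0$,
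$$U_\epsilon(z,v)\leq\mathop{\rm mean}_{|t|=\delta}U_\epsilon(z+tv+t^2a+t^3b,\ v+2ta+3t^2b).$$
For $t\neq0$, the argument on the right is an invertible affine function of $(a,b)$. After averaging over $(a,b)$ with a smooth density, the right side becomes the pairing of $U_\epsilon$ with a test function. Locally in $(z,v)$, these test functions form a bounded family. So the $U_\epsilon$ are locally uniformly bounded above.

For $\zeta\in(TM)^o$ put
$$U^\sharp(\zeta)=\limsup_{\epsilon\to0,\ \zeta'\to\zeta}U_\epsilon(\zeta').$$
This is the infimum of the constants $c$ such that $U\leq c$ near $\zeta$ in the sense of distributions. Hence $U^\sharp$ is independent of the chart, upper semicontinuous and not identically $-\infty$. It satisfies $U^\sharp(\lambda v)=U^\sharp(v)+\log|\lambda|^2$.

Let $\varphi$ be a small immersed disc. Choose $\epsilon_j\to0$ and $\zeta_j\to\varphi'(0)$ which realize $U^\sharp(\varphi'(0))$, and affine maps $A_j\to\mathrm{id}$ with $(A_j\circ\varphi)'(0)=\zeta_j$. The sub-mean value inequality for $U_{\epsilon_j}$ along $A_j\circ\varphi$, together with Fatou's lemma, gives the same inequality for $U^\sharp$ along $\varphi$. Finally, $e^{U^\sharp}$ is bounded by a multiple of $h$, since $Y$ is compact. So subharmonicity extends across the zeros of $\varphi'$, and $e^{U^\sharp}$, extended by zero, is the required pseudo-metric.
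\end{proof}

\subsection{Application to hypersurfaces}

\begin{proof}[Proof of Theorem \ref{dual}]
Suppose that $G_1$ is as in (1) and $G_2$ is as in (2). The upper semicontinuous function $\log(G_1/G_2)$ attains a finite maximum at some $y\in Y$. Since $K_{G_2}(y)>0$, there is a disc with $[\varphi'(0)]=y$ along which $-\log G_2(\varphi')$ is strictly subharmonic near $0$. Then $\log(G_1/G_2)(\varphi')$ is strictly subharmonic near $0$ and has a maximum at $0$, which is impossible.

To show that one of the two exists, we distinguish two cases.

\smallskip
\emph{Case 1: there is a positive definite $T\in\ker D^*$ with $\langle T,\theta\rangle<0$.} Then $L_T^*1=0$, so $g_T$ is constant. By Lemma \ref{hormander} there is a smooth function $u$ with
$$\mathrm{tr}\big(T(\theta+Du)\big)=\langle T,\theta\rangle<0\qquad\text{on }Y.$$
By (\ref{criterion}), the metric $G=he^u$ satisfies (2).

\smallskip
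\emph{Case 2: there is no such $T$.} By Lemma \ref{hormander}, $\ker D^*$ contains a positive definite element $T_0$, namely $g_TT$ for any positive definite $T$. Adding small multiples of $T_0$ shows that $\langle\cdot,\theta\rangle$ is non-negative on the semi-positive elements of $\ker D^*$. Every element of $\mc{E}$ is dominated by a multiple of $T_0$. By the M. Riesz extension theorem, the functional $\langle\cdot,\theta\rangle$ on $\ker D^*$ therefore extends to a positive functional $\alpha$ on $\mc{E}$. Positivity implies that $\alpha$ is continuous.

The functional $\alpha-\theta$ vanishes on $\ker D^*$. By Lemma \ref{hormander}, $D^*$ maps $\mc{E}$ onto the closed subspace of smooth functions with mean zero. By the open mapping theorem, $\alpha-\theta=u\circ D^*$ for a distribution $u$. This means that $\theta+Du=\alpha\geq0$, and Lemma \ref{distribution} gives (1).
\end{proof}

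\begin{proof}[Proof of Corollary \ref{pos}]
Take $d=2n+2$, which lies in the range of Theorem \ref{main} for large $n$. By Ein's theorem \cite{Ein}, all subvarieties of a very general hypersurface of degree at least $2n+2$ in $\mb{P}^{n+1}$ are of general type. A Kostlan hypersurface is very general with probability one. So with probability at least $1-e^{-n}$, it has this property and also satisfies the conclusion of Theorem \ref{main}. Theorem \ref{dual} then provides a smooth complex Finsler metric with $\inf K_G>0$.
\end{proof}

\end{document}
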